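\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}

\title[Suprema of eigenfunctions]{Suprema and excursion probabilities of Schr\"odinger eigenfunctions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random wave model gives the correct law for the suprema of the eigenfunctions of a fixed Schr\"odinger operator, the Laplacian plus white noise on the two-sphere. For every large $j$, the excursion probability of the $j$th eigenfunction $\psi_j$ agrees with that of a random wave up to a factor $1+o(1)$, at all levels up to a power of $j$. For almost every realization of the potential, $\|\psi_j\|_\infty$ is of exact order $\sqrt{\log j}$, with no exceptional subsequence, and the empirical distribution of the normalized suprema converges to the Gumbel law.
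\end{abstract}
\maketitle

\section{Introduction}

Berry \cite{Berry} proposed random waves as a model for the high energy eigenfunctions of chaotic quantum systems. One of the most delicate predictions of the model concerns largest values. On a closed surface, a normalized Laplace eigenfunction of frequency $\lambda$ may be as large as $\lambda^{1/2}$, whereas the supremum of a random wave is of order $\sqrt{\log\lambda}$. Numerical experiments support the second order for chaotic systems \cite{ABST}.

For random waves $f$ themselves, a good deal is known about the \emph{excursion probability}
\begin{equation}\label{exc}
\PP\Big\{\sup_x|f(x)|>u\Big\}.
\end{equation}
The order of the supremum is studied in \cite{BuL,CH}. Feng and Adler \cite{FA} on the sphere, and Feng, Yao and Adler \cite{FYA} on general manifolds, obtained the far tail from Weyl's tube formula and a bound on a critical radius. The question behind this work is whether such formulas describe actual eigenfunctions.

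We answer it for the Anderson Hamiltonian
$$H=-\Delta+\xi\quad\text{on }S^2,$$
where $\xi$ is white noise. The potential is sampled once and does not depend on the energy. The high eigenvalues of $H$ are simple, so no random choice of basis is involved. We find the asymptotics of \eqref{exc} for every high eigenfunction, and deduce the law of the suprema for almost every individual potential.

We now place this among earlier results. Iwaniec and Sarnak \cite{IS} proved a power saving over $\lambda^{1/2}$ for Hecke eigenfunctions on arithmetic surfaces, where $\lambda^{o(1)}$ is conjectured. Ingremeau and Vogel \cite{IV} obtained a power saving in negative curvature after a random pseudodifferential perturbation that depends on the semiclassical parameter. For the Anderson Hamiltonian on surfaces, $L^q$ bounds by powers of $\lambda$ appear in \cite{MoZ}. Note that local convergence to a random wave would give no upper bound on suprema \cite{I}.

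Random bases of spherical harmonics are treated in \cite{Z,Chang}. The splitting of eigenvalues by a smooth potential is described in \cite{W}, and spectral bounds for random potentials are given in \cite{CuMS}. For Wigner matrices, Gaussian eigenvector entries and optimal delocalization were proved by dynamical methods in \cite{BY,BL}. Our argument is static, and uses spectral information at only one, nearly macroscopic, scale.

Section \ref{main} states the results. Section \ref{red} reduces each eigenvalue cluster to a random matrix, and Section \ref{weyl} proves a local Weyl law for this matrix. Section \ref{geom} contains the main step, which concerns the geometry of its eigenframes. The excursion probability is computed in Section \ref{tail}.

\section{Main results}\label{main}

\subsection{The Anderson Hamiltonian}
Integrals over the unit sphere $S^2$ refer to the area measure normalized to have mass one. Let $\cH_m$ be the space of real spherical harmonics of degree $m$, on which $-\Delta=\mu_m:=m(m+1)$. The projection $P_m$ onto $\cH_m$ has kernel $(2m+1)p_m(x\cdot y)$, where $p_m$ is the Legendre polynomial.

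White noise is the series $\xi=\sum g_\alpha\varphi_\alpha$, where $(\varphi_\alpha)$ is an orthonormal basis of spherical harmonics and the $g_\alpha$ are independent standard Gaussians. Let $\xi_k$ be its part of degree at most $k$, and put
$$H_k=-\Delta+\xi_k+c_k,\qquad c_k=\sum_{\ell=1}^k\frac{2\ell+1}{\mu_\ell}.$$
As $k\to\infty$ through powers of two, $H_k$ converges almost surely in the norm resolvent sense to an operator $H$. Constructions of this kind are standard \cite{AC,Mo,MZ}, and we recall one in Section \ref{cutoff}.

Let $E_0\le E_1\le\cdots$ be the eigenvalues of $H$, with real orthonormal eigenfunctions $\psi_j$. The frequencies $\lambda_j=\sqrt{E_j}$ satisfy $\lambda_j^2\sim j$. The $n$th \emph{cluster} consists of the indices $n^2\le j<(n+1)^2$.

\subsection{Random waves}
Let $W_n$ be the centered Gaussian field with covariance $p_n(x\cdot y)$. Then $\Phi_n=W_n/\|W_n\|_2$ is uniformly distributed on the unit sphere of $\cH_n$. It is the random wave under the \emph{spherical ensemble}. Define
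$$\cE_j(u)=\frac{j\,u\,e^{-u^2/2}}{\sqrt{2\pi}}.$$
For $j\sim n^2$, this is the leading term of the expected Euler characteristic of $\{W_n\ge u\}$; see \cite{AT}.

\subsection{Main results}
The first theorem applies to every index $j$, including those at the edges of the clusters.

\begin{thm}\label{t1}
There is $c>0$ such that, as $j\to\infty$, with $n=\lfloor\sqrt j\rfloor$ and uniformly for $1\le u\le j^c$,
$$\PP\{\|\psi_j\|_\infty>u\}\ \sim\ \PP\{\|\Phi_n\|_\infty>u\}\ \sim\ 1-e^{-\cE_j(u)}.$$
\end{thm}

Here $\sim$ means that the ratio tends to one, so the theorem covers probabilities far smaller than any power of $j$. It also shows that
$$G_j:=\tfrac12\|\psi_j\|_\infty^2-\log j-\tfrac12\log\log j+\tfrac12\log\pi$$
converges in distribution to the Gumbel law. The second theorem removes the average over the potential.

\begin{thm}\label{t2}
For almost every $\xi$,
\begin{equation}\label{as}
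\liminf_{j\to\infty}\frac{\|\psi_j\|_\infty}{\sqrt{\log j}}=\sqrt2,\qquad
\sqrt3\le\limsup_{j\to\infty}\frac{\|\psi_j\|_\infty}{\sqrt{\log j}}\le2,
\end{equation}
and, for every $t\in\mathbb R$,
\begin{equation}\label{gumbel}
\lim_{n\to\infty}\frac{\#\{n^2\le j<(n+1)^2:\ G_j\le t\}}{2n+1}=e^{-e^{-t}}.
\end{equation}
\end{thm}

\begin{cor}
Almost surely, $\|\psi_j\|_\infty\asymp\sqrt{\log\lambda_j}$ for all large $j$, and $\|\psi_j\|_\infty\sim2\sqrt{\log\lambda_j}$ along a sequence of density one.
\end{cor}

We expect the upper limit in \eqref{as} to equal $2$, but do not prove this. The random wave behavior here is caused by disorder, and we make no claim about smooth chaotic systems.

The idea of the proof is as follows. Each cluster is described by a symmetric matrix with a smooth density. Condition on its eigenvalues, and on all its eigenvectors except the $K$ that belong to a spectral window. The remaining frame ranges over $SO(K)$, whose Ricci curvature is of order $K$. Near typical frames, the logarithm of the conditional density has second order variation $o(K)$. Curvature therefore forces Gaussian concentration of every eigenvector, however the eigenvalues are spaced. The same concentration controls the error in a Gaussian integration by parts formula, and this yields the exact asymptotics.

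\subsection{Conventions}
Throughout, $n\to\infty$, $N=2n+1$ and $P=P_n$. We use two small absolute constants. The first, $\gamma\le1/2000$, is fixed in Lemma \ref{gauss}, and $\epsilon$ is chosen afterwards. We write $A\prec B$ if $|A|\le N^{C\epsilon}B$ for large $n$, with $C$ independent of $\epsilon$. We take $\epsilon$ so small that each of the finitely many exponents $C\epsilon$ below is less than $\gamma$.

A quantity is \emph{negligible}, written $\negl$, if it is $O(e^{-cN^\epsilon})$ for some $c>0$. An event is \emph{typical} if its complement has negligible probability. All bounds are uniform in the indices involved, so we may intersect polynomially many typical events.

The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_{\tr}$. For symmetric $d\times d$ matrices $A_\alpha$ we use the inequality \cite{T}
\begin{equation}\label{nck}
\PP\Big\{\Big\|\sum g_\alpha A_\alpha\Big\|\ge t\Big\}\le2d\exp\Big(-\frac{t^2}{2\|\sum A_\alpha^2\|}\Big).
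\end{equation}

\section{Reduction to a random matrix}\label{red}

\subsection{Products of spherical harmonics}
Let $T(a,b,\ell)=\frac12\int_{-1}^1p_ap_bp_\ell$. It vanishes unless $s=(a+b+\ell)/2$ is an integer with $s\ge a,b,\ell$. In that case Adams' formula \cite{Ad} reads
$$T(a,b,\ell)=\frac{A_{s-a}A_{s-b}A_{s-\ell}}{(2s+1)A_s},\qquad A_k=4^{-k}\binom{2k}{k}.$$
Put $\omega(k)=(1+|k|)^{-1}$. On the support of $T$ we get the first of the relations
\begin{equation}\label{adams}
T(a,b,\ell)\asymp[\omega(s)\omega(s-a)\omega(s-b)\omega(s-\ell)]^{1/2},\qquad\sum_a(2a+1)T(a,b,\ell)=1.
\end{equation}
The second is the Legendre expansion of $p_bp_\ell$ evaluated at $1$. By the Funk--Hecke formula, multiplication by a function $f$ satisfies
\begin{equation}\label{funk}
\|P_afP_b\|_\HS^2=(2a+1)(2b+1)\sum_\ell T(a,b,\ell)\|P_\ell f\|_2^2.
\end{equation}
For even $\ell\le2n$ we have
$$\nu_\ell:=N^2T(n,n,\ell)\asymp\frac{N^{3/2}}{(1+\ell)(N-\ell)^{1/2}},\qquad\text{so that }\nu_\ell\ge c.$$

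Let $\mathcal F$ be the sum of the corresponding spaces $\cH_\ell$. Let $\mathcal S$ be the space of symmetric operators on $\cH_n$, with inner product $\tr(AB)$. Both have dimension $N(N+1)/2$; this coincidence is special to $S^2$. By \eqref{funk}, the map $f\mapsto PfP$ is an isomorphism from $\mathcal F$ to $\mathcal S$ and vanishes on $\mathcal F^\perp$. The operators $B_\alpha=\nu_\ell^{-1/2}P\varphi_\alpha P$, for $\varphi_\alpha\in\cH_\ell\subset\mathcal F$, form an orthonormal basis of $\mathcal S$.

Hence $X=P\xi P$ is a Gaussian element of $\mathcal S$. Its covariance $\Sigma$ has eigenvalues $\nu_\ell$, so $\|\Sigma^{-1}\|\le C$. By Schur's lemma, the sum of the $B_\alpha^2$ over degree $\ell$ is the scalar $(2\ell+1)/N$. Write $X=X_1+X_2$, where $X_1$ contains the degrees $\ell\le\sqrt N$. Then
\begin{equation}\label{split}
\EE X^2=N,\qquad\EE X_1^2\le C\sqrt N,\qquad\|\operatorname{Cov}X_2\|\le C\sqrt N.
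\end{equation}
By \eqref{nck}, typically
\begin{equation}\label{low}
\|X_1\|+\|\Sigma^{-1}X_1\|\prec N^{1/4},\qquad\|\Sigma^{-1}X\|<N^{1/2+\epsilon}.
\end{equation}

Let $L$ be the least power of two above $\exp(N^{2\epsilon})$, and let $\Lambda=L^{10}$. Let $\Pi$ be the projection onto $\mathcal K=\bigoplus_{m\le\Lambda}\cH_m$. On $\mathcal K$ define
$$M=-\Delta+\Pi\xi_L\Pi,\qquad D=|\Delta+\mu_n|+N,\qquad\widetilde f=D^{-1/2}\Pi f\Pi D^{-1/2}.$$

\begin{lem}\label{weights}
We have $\tr D^{-1}\prec1$ and $\|\sum_\alpha\widetilde\varphi_\alpha^{\,2}\|\prec N^{-1}$. For $f\in\mathcal F$,
$$\|\widetilde f\|_\HS\prec N^{-1}\|PfP\|_\HS.$$
\end{lem}

\begin{proof}
Put $d_a=(2a+1)/(|\mu_a-\mu_n|+N)\le C\omega(a-n)$. Then $\tr D^{-1}=\sum d_a\le C\log\Lambda\prec1$. The kernel of $D^{-1}$ is constant on the diagonal, so Parseval's identity gives $\sum\widetilde\varphi_\alpha^{\,2}=(\tr D^{-1})D^{-1}$. This proves the second bound.

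By \eqref{funk}, the last bound amounts to
$$\sum_{b\le a\le\Lambda}d_ad_bT(a,b,\ell)\prec T(n,n,\ell)\qquad(\ell\le2n\text{ even}).$$
For $a<n/2$ we have $d_a\le C(2a+1)N^{-2}$. By \eqref{adams} these terms contribute $\prec N^{-2}\le CT(n,n,\ell)$. For $a\ge n/2$ we have $s\ge n/2$ and $s-b\ge\ell/2$, and therefore
$$T(a,b,\ell)\le C\big[N^{-1}\omega(\ell)\,\omega(a+b-\ell)\,\omega(\ell+b-a)\big]^{1/2}.$$
Applying $\sum_{|k|\le C\Lambda}\omega(k)\omega(q-k)\prec\omega(q)$ twice gives
$$\sum d_ad_b\,\omega(a+b-\ell)\prec\omega(2n-\ell),\qquad\sum d_ad_b\,\omega(\ell+b-a)\prec\omega(\ell).$$
By Cauchy--Schwarz, the contribution is $\prec N^{-1/2}\omega(\ell)\omega(2n-\ell)^{1/2}\asymp T(n,n,\ell)$.
\end{proof}

\subsection{Removing the high frequencies}\label{cutoff}
We number the eigenvalues of $M$ from zero, as for $H$.

\begin{prop}\label{uv}
The following holds typically. Suppose that the $j$th eigenvalue of $M$ lies in $[0,N^2]$, at distance at least $e^{-N^\epsilon}$ from all the others, and let $\phi$ be a unit eigenvector for it. Then $E_j$ is simple and $\min_\pm\|\psi_j\pm\phi\|_\infty\le N^{-1}$.
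\end{prop}

\begin{proof}
We use the exponential transform of \cite{HL}. Let $\bar\xi=\int\xi$, let $h_k$ be the mean zero solution of $\Delta h_k=\xi_k-\bar\xi$, and let $\vartheta_k=|\nabla h_k|^2-c_k$, which is centered. For $\psi=e^{h_k}v$,
\begin{equation}\label{form}
\langle\psi,H_k\psi\rangle=\int e^{2h_k}\big(|\nabla v|^2+(\bar\xi-\vartheta_k)v^2\big).
\end{equation}
The field $h_{2k}-h_k$ has variance $O(k^{-2})$. Bernstein's inequality gives $\EE\|h_{2k}-h_k\|_{C^{7/8}}\le Ck^{-1/8}\log(2k)$. For $f\in\cH_a$ and $g\in\cH_b$,
$$P_\ell(\nabla f\cdot\nabla g)=\tfrac12(\mu_a+\mu_b-\mu_\ell)P_\ell(fg),$$
and the factor is $O(ab)$ when $|a-b|\le\ell\le a+b$. Write $\mathsf H^s$ for the Sobolev spaces. Wick's formula, \eqref{funk} and \eqref{adams} give
$$\EE\|\vartheta_{2k}-\vartheta_k\|^2_{\mathsf H^{-1/4}}\le C\sum_{k<a\le2k}\ \sum_{1\le b\le a}\frac{\omega(a-b)^{1/2}}{ab}\le Ck^{-1/2}\log(2k).$$
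By hypercontractivity, the variable
\begin{multline*}
B=1+|\bar\xi|+\|h_1\|_{C^{7/8}}+\|\vartheta_1\|_{\mathsf H^{-1/4}}\\
+\sum_{k=1,2,4,\dots}k^{1/16}\big(\|h_{2k}-h_k\|_{C^{7/8}}+\|\vartheta_{2k}-\vartheta_k\|_{\mathsf H^{-1/4}}\big)
\end{multline*}
has an exponential tail. The usual product estimates \cite[Chapter 2]{BCD}, applied in charts, give
\begin{align}
\Big|\int e^{2h}\vartheta v^2\Big|&\le C\|e^{2h}\|_{C^{7/8}}\|\vartheta\|_{\mathsf H^{-1/4}}\|v\|_{\mathsf H^{3/4}}^2,\label{pr1}\\
\|2\nabla h\cdot\nabla v+\vartheta v\|_{\mathsf H^{-1/2}}&\le C\big(\|h\|_{C^{7/8}}+\|\vartheta\|_{\mathsf H^{-1/4}}\big)\|v\|_{\mathsf H^{5/4}}.\label{pr2}
\end{align}
By \eqref{pr1} and interpolation, there is $A\le e^{CB}$ such that the forms of all the $H_k+A$ dominate both $\|\psi\|_2^2$ and $e^{-CB}\|v\|_{\mathsf H^1}^2$. As forms in $v\in\mathsf H^1$ they converge with error $e^{CB}k^{-1/16}$. The limit of \eqref{form} defines $H$, and
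\begin{equation}\label{res}
\|(H_k+A)^{-1}-(H+A)^{-1}\|\le e^{CB}k^{-1/16}.
\end{equation}

Typically $B\le N^\epsilon$. Then $e^{CB}=L^{o(1)}$ and $\|\xi_L\|_\infty\le L^{2+o(1)}$. If $f=(H_L+A)^{-1}g$ with $\|g\|_2=1$, it follows that $\|\Delta f\|_2\le L^3$ and $\|f-\Pi f\|_2\le L^3\Lambda^{-2}$. Since $(M+c_L+A)\Pi f=\Pi g-\Pi\xi_L(f-\Pi f)$, we obtain
\begin{equation}\label{res2}
\|(H_L+A)^{-1}-(M+c_L+A)^{-1}\Pi\|\le2L^{-14}.
\end{equation}
The relevant eigenvalue of $(M+c_L+A)^{-1}\Pi$ is isolated by $L^{-o(1)}$. By \eqref{res} and \eqref{res2}, the $j$th eigenvalues of $H$ and of all $H_k$ with $k\ge L$ are therefore simple and of size at most $L^{o(1)}$. With suitable signs, the eigenfunctions $\psi^k$ of $H_k$ satisfy
$$\|\psi^L-\phi\|_2\le L^{-13},\qquad\|\psi^k-\psi_j\|_2\le k^{-1/17}.$$

Both $\psi^L$ and $\phi$ have $\mathsf H^2$ norm at most $L^3$. The inequality $\|f\|_\infty^2\le C\|f\|_2\|f\|_{\mathsf H^2}$ thus gives $\|\psi^L-\phi\|_\infty\le L^{-4}$. Next, $v=e^{-h_k}\psi^k$ solves
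$$-\Delta v=2\nabla h_k\cdot\nabla v+(\vartheta_k-\bar\xi+E)v,$$
where $E$ is the eigenvalue. By \eqref{pr2}, $\|v\|_{\mathsf H^{3/2}}\le L^{o(1)}\|v\|_{\mathsf H^{5/4}}$, and interpolation gives $\|v\|_{\mathsf H^{3/2}}\le L^{o(1)}$. Hence all the $\psi^k$, and their limit $\psi_j$, have $C^{1/4}$ norm at most $L^{o(1)}$. Interpolating with the $L^2$ bound yields $\|\psi^L-\psi_j\|_\infty\le L^{-c}$.
\end{proof}

\subsection{The cluster matrix and its density}
Put $V=\widetilde{\xi_L}$ and $\kappa=N^{3\epsilon-1/2}$. For $B=PfP$ with $f\in\mathcal F$, write $\widehat B=\widetilde f$. Then $V=V^\perp+\widehat X$. Here $V^\perp$ depends only on the component $\xi^\perp$ of the noise orthogonal to $\mathcal F$, which is independent of $X$. By \eqref{nck} and the proof of Lemma \ref{weights}, typically $\|V^\perp\|<\kappa/2$ and $\|\widehat X\|<\kappa/2$. The same lemma gives
\begin{equation}\label{hat}
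\|\widehat B\|_\HS\prec N^{-1}\|B\|_\HS,\qquad\Big\|\sum_\alpha\widehat B_\alpha^{\,2}\Big\|\prec N^{-1}.
\end{equation}

Say that a $k$-linear map on operators has \emph{size} at most $A$ if it is an integral, against a measure of total variation at most $A$, of maps
$$(V_1,\dots,V_k)\mapsto b_0V_{\pi(1)}b_1\cdots V_{\pi(k)}b_k,$$
where $\pi$ is a permutation and $\|b_i\|\le1$. Size is submultiplicative under products and compositions.

We apply analytic perturbation theory \cite{Kato}. On the circle $|z-\mu_n|=n$, the operator $R_z=D(z+\Delta)^{-1}$ has norm at most $5$. For small $\|V\|$,
$$(z-M)^{-1}=D^{-1/2}\sum_{k\ge0}R_z(VR_z)^kD^{-1/2}.$$
Scaling the potential down to zero shows that the circle encloses exactly the eigenvalues of $M$ with indices in the $n$th cluster. Let $\mathcal Q$ be their spectral projection. Then $U=\mathcal QP(P\mathcal QP)^{-1/2}$ maps $\cH_n$ isometrically onto the range of $\mathcal Q$.

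Integrate the series against $dz$ and $(z-\mu_n)dz$, use $D^{-1/2}P=N^{-1/2}P$ and $X=NPVP$, and expand the inverse square root. The result is
\begin{equation}\label{series}
U^*(M-\mu_n)U=X+N\mathsf F(V),\qquad U=P+\sqrt N\,D^{-1/2}\mathsf G(V).
\end{equation}
Here $\mathsf F$ and $\mathsf G$ are power series starting in degrees two and one respectively, and their terms of degree $k$ have size at most $C^k$.

To define these objects for every noise, fix a real $\chi_0\in C_c^\infty(\mathbb R)$ with $\chi_0(t)=t$ on $[-1,1]$, and put $\chi(t)=\kappa\chi_0(t/\kappa)$. From now on we replace $V$ by $\chi(V)$ on the right sides of \eqref{series}, which typically changes nothing. The \emph{cluster matrix} is
$$Y=X+\Xi(X)\in\mathcal S,\qquad\Xi(X)=N\mathsf F\big(\chi(V^\perp+\widehat X)\big),\qquad\|\Xi\|\le CN\kappa^2\prec1.$$

\begin{prop}\label{density}
Given $\xi^\perp$, the map $X\mapsto Y$ is a diffeomorphism of $\mathcal S$, and $Y$ has a smooth density $e^{-\cV}$. Write $S=\nabla\cV(Y)$.
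\begin{enumerate}
\item[(a)] We have $\|S\|_\HS\le C(N+\|Y\|_\HS)$. On the set $\{\|Y\|\le3\sqrt N\}$ we have $\|\nabla^2\cV\|\prec1$.
\item[(b)] Typically $\|S-\Sigma^{-1}X\|\prec N^{1/4}$.
\item[(c)] For $f\in\cH_n$ we have $(Uf)(x)-f(x)=\langle r_x,f\rangle$, where $\|r_x\|_2\prec1$. As a function of $Y\in\mathcal S$, the vector $r_x$ has Lipschitz constant $\prec N^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Fourier inversion and Duhamel's formula, the $k$th derivative of $V\mapsto\chi(V)$ has size at most $C_k\kappa^{1-k}$. The first three derivatives of $\mathsf F\circ\chi$ therefore have sizes $O(\kappa)$, $O(1)$ and $O(\kappa^{-1})$. The last improves to $O(1)$ where $\|V\|<\kappa$. We combine this with \eqref{hat} and with
$$\sum_\alpha\|a\widehat B_\alpha b\|_\HS^2\le\|a\|^2\,\Big\|\sum_\alpha\widehat B_\alpha^{\,2}\Big\|\,\|b\|_\HS^2$$
and its adjoint. For unit vectors $B,B'\in\mathcal S$ we obtain
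\begin{gather*}
\|\Xi'[B]\|_\HS\prec N^{-1/2},\qquad\|\Xi''[B,B']\|_{\tr}\prec N^{-1},\\
\sum_\alpha\|\Xi''[B,B_\alpha]\|_\HS^2\prec N^{-1},\qquad\sum_\alpha\|\Xi'''[B,B',B_\alpha]\|_\HS^2\prec N^{-2}.
\end{gather*}
The last bound improves to $N^{-3}$ where $\|V\|<\kappa$.

The first bound shows that $X\mapsto Y$ is a diffeomorphism. With $J=1+\Xi'$ and $\mathcal L=\log\det J$,
$$\cV(Y)=\tfrac12\langle X,\Sigma^{-1}X\rangle+\mathcal L(X)+\text{const}.$$
Writing $\operatorname{Tr}$ for the trace on $\mathcal S$, we have
\begin{align*}
\mathcal L'[B]&=\operatorname{Tr}(J^{-1}\Xi''[B,\cdot]),\\
\mathcal L''[B,B']&=\operatorname{Tr}(J^{-1}\Xi'''[B,B',\cdot])-\operatorname{Tr}(J^{-1}\Xi''[B,\cdot]J^{-1}\Xi''[B',\cdot]).
\end{align*}
The Hilbert--Schmidt norm of $J^{-1}$ on $\mathcal S$ is at most $2N$. Hence $\mathcal L'[B]\prec N^{1/2}$ and $\mathcal L''[B,B']\prec1$, and the latter improves to $N^{-1/2}$ where $\|V\|<\kappa$.

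Regard $S$ as a function of $X$. The chain rule gives $J^*S=\Sigma^{-1}X+\nabla\mathcal L$. Consequently
\begin{gather}
\|S-\Sigma^{-1}X\|_\HS\prec N^{-1/2}\|\Sigma^{-1}X\|_\HS+N^{1/2},\label{s1}\\
\langle S'[B],JB'\rangle=\langle\Sigma^{-1}B,B'\rangle+\mathcal L''[B,B']-\langle S,\Xi''[B,B']\rangle.\label{s2}
\end{gather}
The first claim of (a) follows from \eqref{s1}. If $\|Y\|\le3\sqrt N$, then $\|S\|\le CN$, so \eqref{s2} gives $\|S'\|\prec1$. Since $\nabla^2\cV=S'J^{-1}$, this proves (a).

For (b), fix $\xi^\perp$ with $\|V^\perp\|<\kappa/2$, and put $S^\flat=S-\Sigma^{-1}X$. Typically $X$ lies in the convex set
$$\Omega=\{\|V^\perp+\widehat X\|<\kappa,\ \|\Sigma^{-1}X\|<N^{1/2+\epsilon}\}.$$
There $\|S\|\prec N^{1/2}$ by \eqref{s1}, so $S^\flat$ has Lipschitz constant $\prec N^{-1/2}$ by \eqref{s2}. By Kirszbraun's theorem, $S^\flat|_\Omega$ extends to a map $F:\mathcal S\to\mathcal S$ with the same constant.

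Since $\int\nabla e^{-\cV}=0$, we have $\EE S^\flat=0$. The variables $F(X)$ and $S^\flat$ typically agree and have polynomially bounded second moments, so $\EE F(X)$ is negligible. Also $\|X_1\|_\HS\prec N^{3/4}$, both typically and in mean. It follows that $\|\EE F(X_2)\|\prec N^{1/4}$ and that, typically, $\|F(X)-F(X_2)\|\prec N^{1/4}$.

For a unit vector $v$, \eqref{split} shows that $\langle v,F(X_2)v\rangle$ has Lipschitz constant $\prec N^{-1/4}$ in the variables $g_\alpha$. Gaussian concentration and a $\frac14$-net of $9^N$ unit vectors give $\|F(X_2)-\EE F(X_2)\|\prec N^{1/4}$, outside an event of probability $e^{-N}$. This proves (b).

Finally, $r_x=\sqrt N\,\mathsf G(\chi(V))^*D^{-1/2}\Pi\delta_x$, and $\|D^{-1/2}\Pi\delta_x\|_2^2=\tr D^{-1}\prec1$. The map $\mathsf G\circ\chi$ has norm $O(\kappa)$ and derivative of size $O(1)$. Part (c) now follows from \eqref{hat}.
\end{proof}

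\section{A local Weyl law}\label{weyl}

We need the spectral projection kernels of $Y/\sqrt N$ at the single scale
$$\eta=N^{-1/50}.$$
We also need to know that $S$ is nearly scalar on the corresponding spectral subspaces.

Both facts will follow from results of Bandeira, Boedihardjo and van Handel \cite[Sections 2.1 and 2.2]{BBH}. Let $A=A_0+\sum g_\alpha A_\alpha$ be a self-adjoint $d\times d$ Gaussian matrix. Let $A_{\rm free}=A_0\otimes1+\sum A_\alpha\otimes s_\alpha$, where $(s_\alpha)$ is a free semicircular family with trace $\tau$. Put $\sigma^2=\|\sum A_\alpha^2\|$ and $\upsilon^2=\|\operatorname{Cov}A\|$. Then, with probability at least $1-e^{-t^2}$,
\begin{equation}\label{b1}
\operatorname{sp}A\subset\operatorname{sp}A_{\rm free}+C\big(\sqrt{\upsilon\sigma}\,(\log d)^{3/4}+\upsilon t\big)[-1,1].
\end{equation}
Moreover, for smooth compactly supported $f$,
\begin{equation}\label{b2}
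\|\EE f(A)-(\mathrm{id}\otimes\tau)f(A_{\rm free})\|\le C\upsilon^2\sigma^2\|f\|_{W^{6,1}}.
\end{equation}

Let $\varrho$ be the semicircle law on $[-2,2]$. For $|e|\le2$ put $\rho(e)=\eta(2-|e|+\eta)^{1/2}$. An interval centered at $e$ of length comparable to $\eta$ has $\varrho$-mass comparable to $\rho(e)$, and $\rho(e)\ge\eta^{3/2}$.

\begin{prop}\label{lwl}
Write $Q_I=\mathbf1_I(Y/\sqrt N)$. There is a deterministic number $\beta=O(1)$ such that the event $\cG$ on which the following statements hold is typical.
\begin{enumerate}
\item[(a)] $\|Y\|\le(2+\eta/2)\sqrt N$.
\item[(b)] $|N^{-1}Q_I(x,y)-\varrho(I)p_n(x\cdot y)|\le CN^{-1/20}$ for all intervals $I$ and all $x,y\in S^2$.
\item[(c)] $\|Q_I(S-\beta e\sqrt N)Q_I\|\le C\sqrt{N\rho(e)}$ whenever $|e|\le2$ and $I\subset[e-2\eta,e+2\eta]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbf a$ be the positive multiple of $X_2$ with $\EE\mathbf a^2=1$. Write $N^{-1/2}\Sigma^{-1}X_2=\beta\mathbf a+\mathbf b$, with $\beta$ chosen so that $\EE\mathbf{ab}=\EE\mathbf{ba}=0$. This is possible because all these second moments are scalars. Both $\beta$ and $\EE\mathbf b^2$ are bounded. By \eqref{split}, both matrices have $\upsilon\le CN^{-1/4}$. By \eqref{low} and Proposition \ref{density}(b), typically
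\begin{equation}\label{approx}
\|Y/\sqrt N-\mathbf a\|+\|S/\sqrt N-\beta\mathbf a-\mathbf b\|\prec N^{-1/4}.
\end{equation}
In the noncrossing Wick formula, each innermost pair contributes a scalar. Hence $\mathbf a_{\rm free}$ and $\mathbf b_{\rm free}$ are free semicircular elements, and $(\mathrm{id}\otimes\tau)f(\mathbf a_{\rm free})=\int f\,d\varrho$. Part (a) follows from \eqref{b1} and \eqref{approx}.

For (b), let $\delta=N^{-1/20}$, and let $f$ be the indicator of an interval in $[-4,4]$, smoothed at scale $\delta$. The error in \eqref{b2} is $O(N^{-1/2}\delta^{-5})$. For $\|v\|_2\le2$, the variable $\langle v,f(\mathbf a)v\rangle$ has Lipschitz constant $O(\delta^{-1}N^{-1/4})$ in the $g_\alpha$. Fourier inversion and \eqref{approx} give $\|f(Y/\sqrt N)-f(\mathbf a)\|\prec\delta^{-2}N^{-1/4}$.

Bounding $\mathbf1_I$ above and below by such functions, we find that typically
$$\langle v,Q_Iv\rangle=\varrho(I)\|v\|_2^2+O(\delta).$$
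Let $k_x\in\cH_n$ be the reproducing vector at $x$, so that $\langle k_x,k_y\rangle=Np_n(x\cdot y)$. Take $v=(k_x\pm k_y)/\sqrt N$ and polarize. Nets of polynomial size for $x$, $y$ and the endpoints of $I$ complete the proof of (b).

For (c), let $b=((\mathbf a_{\rm free}-e)^2+\eta^2)^{-1/2}$. Then $\|b\|\le\eta^{-1}$ and $\int((s-e)^2+\eta^2)^{-1}d\varrho(s)\le C\rho(e)\eta^{-2}$. Since the trace is faithful, norms and spectra may be computed in the Fock model of a free semicircular pair. There $\mathbf b_{\rm free}$ is a bounded multiple of $l+l^*$, where $l$ is a creation operator with $l^*f(\mathbf a_{\rm free})l=\int f\,d\varrho$. Thus $\|b\,\mathbf b_{\rm free}b\|\le C\sqrt{\rho(e)}\,\eta^{-2}$. With a small $c>0$, it follows that
$$(\mathbf a_{\rm free}-e)^2+\eta^2+t\,\mathbf b_{\rm free}\ge\eta^2/2\qquad\text{for }|t|\le t_e:=c\eta^2/\sqrt{\rho(e)}.$$
The left side is a Schur complement in the free model of
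$$\begin{pmatrix}\eta^2+t\mathbf b&\mathbf a-e\\ \mathbf a-e&-1\end{pmatrix}.$$
That free model therefore has no spectrum within $c'\eta^2$ of zero.

The error in \eqref{b1} is $O(N^{-1/8}\log N)=o(\eta^2)$ outside a negligible event. Using a net, we conclude that typically the block matrix is invertible for all $|e|\le2$ and $|t|\le t_e$. Its Schur complement is positive at $t=0$, hence for all these $t$ by continuity. Taking $t=\pm t_e$ gives, for unit vectors $v$,
$$|\langle v,\mathbf bv\rangle|\le t_e^{-1}\big(\eta^2+\|(\mathbf a-e)v\|_2^2\big).$$
If $v$ is in the range of $Q_I$, then $\|(\mathbf a-e)v\|_2\le3\eta$, and the right side is $O(\sqrt{\rho(e)})$. Since $\eta\le\sqrt{\rho(e)}$, part (c) follows from \eqref{approx}.
\end{proof}

Let $\theta_1<\dots<\theta_N$ be the eigenvalues of $Y$. Let $f_1,\dots,f_N\in\cH_n$ be its unit eigenvectors, with independent uniform signs. Given $\xi^\perp$, their joint density with respect to Lebesgue and Haar measure is proportional to
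\begin{equation}\label{joint}
e^{-\cV(Y)}\prod_{k<l}(\theta_l-\theta_k).
\end{equation}

\begin{cor}\label{link}
Typically $\min_\pm\|\psi_{n^2+i-1}\pm Uf_i\|_\infty\le N^{-1}$ for all $1\le i\le N$.
\end{cor}

\begin{proof}
Let $\delta=e^{-N^\epsilon}$, and consider the event $\cG\cap\{\theta_{i+1}-\theta_i<\delta\}$. For $t\in\delta\mathbb Z\cap[0,N^{-2}]$, add $t$ to every $\theta_k$ with $k>i$. The images of the event are disjoint. Each shift increases the product in \eqref{joint}, and changes $\cV$ by $O(1)$ by Proposition \ref{density}(a). The event therefore has probability $O(N^2\delta)$. Now apply \eqref{series} and Proposition \ref{uv}.
\end{proof}

\section{Local geometry of the eigenframe}\label{geom}

Fix $1\le i\le N$, and put
$$w=\eta\sqrt N,\qquad\mathcal I=\{k:|\theta_k-\theta_i|\le w\},\qquad K=|\mathcal I|.$$
Let $Q$ be the projection onto the span of $(f_k)_{k\in\mathcal I}$. Condition on $\xi^\perp$, on all the eigenvalues, on the $f_k$ with $k\notin\mathcal I$, and on the orientation of $(f_k)_{k\in\mathcal I}$.

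The remaining frame ranges over a copy of $SO(K)$, which we call a \emph{fiber} and equip with the Hilbert--Schmidt Riemannian metric. By \eqref{joint}, its conditional law $\PP'$ has density proportional to $e^{-\cV(Y)}$. Both $K$ and $Q$ are constant on a fiber.

Let $e$ be the point of $[-2,2]$ nearest to $\theta_i/\sqrt N$, and put
$$Y^\circ=Q(Y-\theta_i)Q,\qquad S^\circ=Q(S-\beta e\sqrt N)Q.$$
Clearly $\|Y^\circ\|\le w$. On $\cG$, Proposition \ref{lwl} gives $K\asymp N\rho(e)\ge N^{0.97}$ and
\begin{equation}\label{window}
\Big|\frac{Q(x,y)}K-p_n(x\cdot y)\Big|\le C\eta,\qquad\|S^\circ\|\le C\sqrt K,\qquad w\le CN^{-1/200}\sqrt K.
\end{equation}

\subsection{Concentration on a fiber}
The Ricci curvature of $SO(K)$ is $(K-2)/4$; see \cite[Appendix F]{AGZ}. We use the Riemannian Pr\'ekopa--Leindler inequality of \cite{CMS}, in the following form. Suppose that a closed manifold has $\operatorname{Ric}\ge\varkappa$, and that nonnegative functions satisfy
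$$F(z)\ge e^{-\varkappa d(x,y)^2/8}\sqrt{F_0(x)F_1(y)}$$
whenever $z$ is a midpoint of $x$ and $y$. Then $(\int F)^2\ge\int F_0\int F_1$.

Concentration on $SO(K)$ goes back to \cite{GM}, and the use of Pr\'ekopa--Leindler inequalities to prove concentration goes back to \cite{Ma}. The advantage of this route is that we need information on $S$ only at the endpoints of geodesics.

\begin{lem}\label{conc}
On a fiber that meets $\cG$, let $\phi$ be a function of $(Y,f_i)$ that is odd in $f_i$. Suppose that its restriction to $\cG$ has Lipschitz constant $A$. Then, for $t>0$,
$$\PP'(\cG\cap\{|\phi|\ge t\})\le2\exp\big(-Kt^2/(16A^2)\big).$$
\end{lem}

\begin{proof}
A geodesic rotates the frame by $e^{sZ}$, $0\le s\le1$, where $Z=QZQ$ is antisymmetric. Its length is $d=\|Z\|_\HS$. Along it $Y_s=e^{sZ}Y_0e^{-sZ}$. Since $[Z,Y]=[Z,Y^\circ]$,
\begin{equation}\label{speed}
\|\dot Y_s\|_\HS\le2wd,\qquad\|\ddot Y_s\|_{\tr}\le4wd^2.
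\end{equation}
Moreover, $\ddot Y_s$ is traceless and equals $Q\ddot Y_sQ$.

Suppose that the initial point is in $\cG$, and let $S$ be the gradient there. The matrices $Y_s$ lie in the convex set $\{\|Y\|\le3\sqrt N\}$. Taylor's formula in $\mathcal S$ and Proposition \ref{density}(a) give
$$\cV(Y_s)-\cV(Y_0)-\langle S,Y_s-Y_0\rangle\prec w^2d^2.$$
Since $\langle S,\ddot Y_s\rangle=\langle S^\circ,\ddot Y_s\rangle$, we also have
$$|\langle S,Y_s-Y_0-s\dot Y_0\rangle|\le Cw\sqrt K\,d^2.$$
By \eqref{window}, both errors are $o(K)d^2$. Using them at $s=1/2$ and $s=1$, we get
$$\cV(Y_{1/2})\le\tfrac12\cV(Y_0)+\tfrac12\cV(Y_1)+o(K)d^2.$$

The sets $\cG_\pm=\cG\cap\{\pm\phi\ge t\}$ are at distance at least $r=2t/A$. Apply the Pr\'ekopa--Leindler inequality with
$$F_0=\mathbf1_{\cG_+}e^{-\cV},\qquad F_1=\mathbf1_{\cG_-}e^{-\cV},\qquad F=e^{-Kr^2/64}e^{-\cV}.$$
This gives $\PP'(\cG_+)\PP'(\cG_-)\le e^{-Kr^2/32}$. Changing the signs of $f_i$ and of one other vector of the frame preserves the fiber, the matrix $Y$ and the law $\PP'$. It exchanges $\cG_+$ and $\cG_-$, so the two probabilities are equal.
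\end{proof}

\begin{prop}\label{three}
For each $x\in S^2$, typically
$$f_i(x)\prec1,\qquad\langle f_i,[Y,S]Qk_x\rangle\prec N^{-1/200}K.$$
Moreover, typically $\big|\|\psi_{n^2+i-1}\|_\infty-\|f_i\|_\infty\big|\le3N^{-1/4}$.
\end{prop}

\begin{proof}
We apply Lemma \ref{conc} three times. By \eqref{window}, $\|Qk_x\|_2^2\le2K$. Thus $f_i(x)=\langle f_i,Qk_x\rangle$ has Lipschitz constant at most $\sqrt{2K}$, which gives the first bound.

The second function equals $\langle f_i,[Y^\circ,S^\circ]Qk_x\rangle$. Between two points of $\cG$ at distance $d$ in a fiber, both $Y^\circ$ and $S^\circ$ change by $\prec wd$. This follows from \eqref{speed} and Proposition \ref{density}(a). The commutator therefore changes by $\prec(w\sqrt K+w^2)d$, and its norm is $O(w\sqrt K)$. By \eqref{window}, the function has Lipschitz constant $\prec N^{-1/200}K^{3/2}$ on $\cG$. This gives the second bound.

By Proposition \ref{density}(c) and \eqref{speed}, the function $\langle r_x,f_i\rangle$ has Lipschitz constant $\prec1$. The probability that $\cG$ occurs and this function exceeds $N^{-1/4}$ in absolute value is thus at most $\exp(-N^{0.4})$. Take a union bound over a $(2\Lambda)^{-1}$-net of $S^2$, which has $\exp(O(N^{2\epsilon}))$ points. Since $Uf_i-f_i$ has degree at most $\Lambda$, Bernstein's inequality gives $\|Uf_i-f_i\|_\infty\le2N^{-1/4}$. Corollary \ref{link} completes the proof.
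\end{proof}

\subsection{Integration by parts}
Let $\mathcal N$ be an $N^{-3}$-net of $S^2$ with $O(N^6)$ points. Consider the vector $Z$ with coordinates $Z_{(i,x)}=f_i(x)$, for $i\le N$ and $x\in\mathcal N$. The covariance of the corresponding values of $N$ independent copies of $W_n$ is
$$\Gamma'_{(i,x),(k,y)}=\delta_{ik}\,p_n(x\cdot y).$$
We use infinitesimal rotations, in the spirit of \cite{Me}, to show that $Z$ nearly satisfies the Gaussian integration by parts formula with this covariance.

\begin{prop}\label{stein}
There are random variables $\zeta_a$ and $\Gamma_{ab}$ such that
\begin{equation}\label{ibp}
\EE[(Z_a+\zeta_a)g(Z)]=\sum_b\EE[\Gamma_{ab}\,\partial_bg(Z)]
\end{equation}
for all bounded smooth $g$ with bounded gradient. The variable
\begin{equation}\label{delta}
\delta=\max_{a,b}\big(|\zeta_a|+|\Gamma_{ab}-\Gamma'_{ab}|\big)
\end{equation}
is typically at most $N^{-8\gamma}$, and $\EE\delta^2\le N^C$.
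\end{prop}

\begin{proof}
Let $a=(i,x)$, and work on an arbitrary fiber for the index $i$. For $k\in\mathcal I\setminus\{i\}$, let $\mathcal R_k$ be the vector field given by $\dot f_i=f_k$ and $\dot f_k=-f_i$. It preserves Haar measure. Hence $\mathcal R=\sum_kf_k(x)\mathcal R_k$ has divergence $-(K-1)f_i(x)$.

With $v=Qk_x$, the field $\mathcal R$ rotates the frame by the generator $vf_i^T-f_iv^T$. Therefore
\begin{align*}
\mathcal R\cV&=\langle S,[vf_i^T-f_iv^T,Y]\rangle=2\langle f_i,[Y,S]Qk_x\rangle,\\
\mathcal Rf_k(y)&=\delta_{ik}Q(x,y)-\mathbf1_{k\in\mathcal I}f_k(x)f_i(y).
\end{align*}
The divergence of $g(Z)e^{-\cV}\mathcal R$ integrates to zero. Divide this identity by $K$ and average over the fibers. We obtain \eqref{ibp} with
$$\zeta_{(i,x)}=\frac{2\langle f_i,[Y,S]Qk_x\rangle-f_i(x)}K,\qquad\Gamma_{(i,x),(k,y)}=\frac{\mathcal Rf_k(y)}K.$$
By \eqref{window} and Proposition \ref{three}, typically $\delta\prec N^{-1/200}$. This suffices because $\gamma\le1/2000$. The moment bound follows from Proposition \ref{density}(a) and $\|Y\|\le\|X\|+N$.
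\end{proof}

\section{The excursion probability}\label{tail}

\subsection{A comparison with relative error}
We use Gaussian interpolation with a smoothed maximum, as in \cite{CCK}. The test function is chosen so that its derivatives are controlled by the function itself. This turns the usual additive error into a relative one.

\begin{lem}\label{comp}
Let $Z$ be an integrable random vector of dimension $d\le N^C$ satisfying \eqref{ibp}, and let $Z'$ be centered Gaussian with covariance $\Gamma'$. Suppose that the variable \eqref{delta} is typically at most $N^{-8\gamma}$ and that $\EE\delta^2\le N^C$. Given $k\le N^\gamma$ nonempty sets of coordinates $I_1,\dots,I_k$, put
$$m(z)=\min_{r\le k}\max_{a\in I_r}|z_a|,\qquad u_\pm=u\pm N^{-\gamma}.$$
Then, uniformly in $u$,
\begin{align*}
\PP\{m(Z)>u_+\}&\le(1+o(1))\,\PP\{m(Z')>u_-\}+\negl,\\
\PP\{m(Z)\le u_-\}&\le(1+o(1))\,\PP\{m(Z')\le u_+\}+\negl\qquad\text{if }k=1.
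\end{align*}
Both inequalities also hold with $Z$ and $Z'$ exchanged.
\end{lem}

\begin{proof}
Let $b=N^{2\gamma}$, $T_r(z)=2e^{-bu}\sum_{a\in I_r}\cosh(bz_a)$ and $\phi=\prod_rT_r/(1+T_r)$. Direct differentiation gives
\begin{equation}\label{self}
\sum_a|\partial_a\phi|+\sum_{a,a'}|\partial_a\partial_{a'}\phi|\le Ck^2b^2\phi\le CN^{6\gamma}\phi.
\end{equation}
Take $Z'$ independent of $(Z,\zeta,\Gamma)$. Put $Z_t=\sqrt t\,Z+\sqrt{1-t}\,Z'$ and $F(t)=\EE\phi(Z_t)$. By \eqref{ibp} and Gaussian integration by parts,
$$F'(t)=\frac12\sum_{a,a'}\EE\big[(\Gamma_{aa'}-\Gamma'_{aa'})\partial_a\partial_{a'}\phi(Z_t)\big]-\frac1{2\sqrt t}\sum_a\EE\big[\zeta_a\partial_a\phi(Z_t)\big].$$
By Cauchy--Schwarz, $\EE[\delta\mathbf1_{\delta>N^{-8\gamma}}]$ is negligible. Hence
$$|F'(t)|\le Ct^{-1/2}\big(N^{-2\gamma}F(t)+\negl\big).$$
Gronwall's inequality gives $F(1)=(1+o(1))F(0)+\negl$.

If $m(z)\ge u_+$, then $\phi(z)\ge1-ke^{-N^\gamma}$. If $m(z)\le u_-$, then $\phi(z)\le2de^{-N^\gamma}$. This proves the first inequality and its exchanged form. For $k=1$, the function $1-\phi=1/(1+T_1)$ also satisfies \eqref{self}, and the same argument gives the second.
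\end{proof}

\subsection{Suprema of random waves}
Write $\cE=\cE_{n^2}(u)$. For $1\le u\le N^{\epsilon/3}$, changing $u$ by $O(N^{-\gamma})$ multiplies $\cE$ by $1+o(1)$. In the same range, negligible quantities are $o(1-e^{-\cE})$.

The Gaussian fields below, and the $f_i$, typically have gradients at most $N^2$. We may therefore replace their suprema by maxima over $N^{-3}$-nets, at a cost of $O(N^{-1})$ in the level. We use these facts without further comment.

\begin{lem}\label{gauss}
Uniformly for $1\le u\le N^{\epsilon/3}$,
$$\PP\{\|W_n\|_\infty>u\}\sim1-e^{-\cE}.$$
If in addition $u\ge\sqrt{\log N}$, then $\PP\{\|W_n\|_\infty\le u\}\le2e^{-\cE/2}+\negl$.
\end{lem}

\begin{proof}
For $1\le u\le\sqrt{\log N}$ we have $\cE\to\infty$ uniformly. By monotonicity it is therefore enough to treat $u\ge\sqrt{\log N}$.

Let $\Psi$ be the stationary Gaussian field on $\mathbb R^2$ with covariance $J_0(|y|)=1-|y|^2/4+O(|y|^4)$. Put $q(u)=(2\pi)^{-3/2}ue^{-u^2/2}$. For a fixed square $A$, Pickands' theorem \cite[Theorem 7.1]{P} gives
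$$\PP\Big\{\sup_A\Psi>u\Big\}\sim\tfrac12|A|\,q(u)\qquad(u\to\infty).$$
Since $\inf J_0>-1$, Gaussian concentration applied to $(\Psi(y)-\Psi(y'))/2$ shows that exceedances of both signs have probability $o(q(u))$. Thus $\PP\{\sup_A|\Psi|>u\}\sim|A|q(u)$.

In the same way, simultaneous exceedances in two fixed disjoint closed squares have probability $o(q(u))$. For unit squares at distance at least one, this probability is at most $e^{-(1+c_0)u^2/2}$ for large $u$, with an absolute $c_0>0$. Fix $\gamma\le\min(c_0/240,1/2000)$ and put $R=\lfloor N^{40\gamma}\rfloor$, so that $R^2\le e^{c_0u^2/2}$. Then
\begin{equation}\label{square}
\PP\Big\{\sup_{[0,R]^2}|\Psi|>u\Big\}\sim R^2q(u)=o(1).
\end{equation}
The upper bound is a union bound over unit squares. For the lower bound, shrink these squares by a fixed factor close to one and apply Bonferroni's inequality.

Since $|W_n|$ is even, it suffices to consider a hemisphere. A \emph{cell} of side $r$ is the image of $[0,r]^2$ under a map $y\mapsto\exp_x(y/n)$. In rows along the parallels, place $\mathsf m=(1-o(1))2\pi n^2/R^2$ cells of side $R$, at distance at least $\sqrt R/n$ from each other and from the equator. The rest of the hemisphere has an $n^{-1}$-neighborhood of area $o(1)$. It can thus be covered by $o(n^2)$ cells of side one.

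We use two classical estimates \cite{Sz}. Bernstein's bound $|p_n(\cos\theta)|\le(n\sin\theta)^{-1/2}$ shows that covariances between different large cells are $O(R^{-1/4})=O(N^{-10\gamma})$. Hilb's formula shows that within a cell the covariance is $J_0(|y-y'|)+O(N^{-1/2})$.

A Gaussian vector satisfies \eqref{ibp} with $\zeta=0$ and with $\Gamma$ equal to its covariance. Lemma \ref{comp} therefore compares $W_n$ on the large cells with $\mathsf m$ independent copies of $\Psi$ on $[0,R]^2$. By \eqref{square} and the identity $2\pi n^2q(u)=\cE$, these copies all stay within $[-u,u]$ with probability $e^{-(1+o(1))\cE}$. This proves the second assertion. It also shows that an exceedance in some large cell has probability $(1+o(1))(1-e^{-\cE})$.

Applying Lemma \ref{comp} to each small cell separately, we see that an exceedance elsewhere has probability $o(n^2q(u))=o(\cE)$. This proves the first assertion when $\cE$ stays bounded. When $\cE\to\infty$, the large cells alone show that the probability tends to one.
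\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Write $j=n^2+i-1$, and take $c=\epsilon/7$. By Proposition \ref{stein}, Lemma \ref{comp} applies with $k=1$ and $I_1=\{i\}\times\mathcal N$. Together with Lemma \ref{gauss}, it gives
$$\PP\{\|f_i\|_\infty>u\}\sim1-e^{-\cE}.$$
Proposition \ref{three} transfers this to $\psi_j$, and $\cE_j(u)\sim\cE$. Finally, $N\|W_n\|_2^2$ is a chi-squared variable with $N$ degrees of freedom, so typically $\|W_n\|_2=1+O(N^{-1/4})$. Since $uN^{-1/4}\le N^{-\gamma}$, Lemma \ref{gauss} gives the same asymptotics for $\Phi_n$. \qed

\subsection{Proof of Theorem \ref{t2}}
Fix $t$, put $p=e^{-e^{-t}}$, and define $u>0$ by
$$u^2/2=t+\log n^2+\tfrac12\log\log n^2-\tfrac12\log\pi.$$
Then $\cE\to e^{-t}$. For $j$ in the $n$th cluster, the condition $G_j\le t$ reads $\|\psi_j\|_\infty\le u+O(N^{-1})$.

Let $k=\lceil\log^2N\rceil$, and choose any $k$ distinct indices in the cluster. Apply Lemma \ref{comp} twice: first with one set of coordinates for each index, and then with the union of these sets. The comparison fields are independent copies of $W_n$. Proposition \ref{three} and Lemma \ref{gauss} therefore give
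\begin{align*}
\PP\{G_j>t\text{ for all }k\text{ indices}\}&\le(1-p+o(1))^k,\\
\PP\{G_j\le t\text{ for all }k\text{ indices}\}&\le(p+o(1))^k.
\end{align*}
Fix $s>0$, and suppose that a proportion at least $p+s$ of the cluster satisfies $G_j\le t$. Then a proportion at least $(p+s/2)^k$ of its $k$-element subsets consist of such indices. By Markov's inequality this has probability at most $e^{-c_s\log^2N}$. The same argument applies to the indices with $G_j>t$. The Borel--Cantelli lemma proves \eqref{gumbel} for rational $t$, and monotonicity extends it to all $t$.

It remains to prove \eqref{as}. Fix a small $s>0$. By Theorem \ref{t1}, the probabilities $\PP\{\|\psi_j\|_\infty>(2+s)\sqrt{\log j}\}$ are summable. Hence the upper limit is at most $2$.

For $u=(\sqrt2-s)\sqrt{\log n^2}$ we have $\cE\ge n^s$. By Proposition \ref{three} and the lower tail bounds in Lemmas \ref{comp} and \ref{gauss}, the probability $\PP\{\|\psi_j\|_\infty\le u\}$ decays faster than any power of $j$. So the lower limit is at least $\sqrt2$, and \eqref{gumbel} shows that it equals $\sqrt2$.

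Finally, let $u=(\sqrt3-s)\sqrt{\log n^2}$, so that $\cE\to0$ and $N\cE\ge n^s$. Apply Lemma \ref{comp} with a single set containing all the coordinates. This gives
$$\PP\Big\{\max_{n^2\le j<(n+1)^2}\|\psi_j\|_\infty\le u\Big\}\le2(1-\cE/2)^N+\negl,$$
which is summable in $n$. Hence the upper limit is at least $\sqrt3$. \qed

\end{document}
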